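\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Rrank}{\mathrm{rank}_{\R}}
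\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}

\title[Quotients of finite volume]{An obstruction to finite-volume quotients of reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected real linear simple Lie group and $H\neq G$ a noncompact reductive subgroup whose normalizer has the same real rank as~$G$. We prove that no discrete subgroup of $G$ acts properly discontinuously on $G/H$ with a quotient of finite volume. In particular, $\SL(n,\K)/\SL(m,\K)$ has no quotient of finite volume for $n>m\geq 2$ and $\K=\R$, $\C$, or the quaternions. This settles the finite-volume form of a conjecture of Kobayashi. The proof is a comparison of volumes, which does not require cocompactness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

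\subsection{Quotients of finite volume}

Let $G$ be a connected real linear simple Lie group, and let $G/H$ be of \emph{reductive type}: the closed subgroup $H$ has finitely many connected components and is stable under a Cartan involution of~$G$. Then $G/H$ carries a $G$-invariant measure. By a \emph{quotient} of $G/H$ we mean an orbifold $\Gamma\backslash G/H$, where $\Gamma$ is a discrete subgroup of $G$ acting properly discontinuously on $G/H$. The following problem goes back to Kobayashi \cite{kob89,kob97}.

\begin{question}\label{q:volume}
Which spaces $G/H$ admit a quotient of finite volume?
\end{question}

For compact $H$ the question asks for a lattice in~$G$, and one always exists \cite{bor63}. For noncompact~$H$, examples arise from lattices of reductive subgroups of $G$ acting properly and transitively on $G/H$ \cite{kob89}.

Most work on nonexistence has dealt with \emph{compact} quotients. The methods include cohomology \cite{kob92,bl92,mor17,tho15}, rigidity of cocycles \cite{zim94,lmz95,lz95}, unitary representations \cite{mar97,sha00}, sharpness and Anosov representations \cite{kt}, and the homotopy theory of sphere bundles \cite{kmt}. A quotient of finite volume offers much less to work with. It has no fundamental class, the group $\Gamma$ is not known to be finitely generated, and the Cartan projection of $\Gamma$ is not known to move linearly away from that of~$H$.

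Two classical obstructions do not depend on compactness, because they restrict all proper actions. If $\Rrank(H)=\Rrank(G)$, then $\Gamma$ is finite (the Calabi--Markus phenomenon, see \cite{kob89}). For some further spaces, such as $\SL(2\ell+1,\R)/\SL(2\ell,\R)$, Benoist \cite{ben96} proved that $\Gamma$ is virtually abelian. To our knowledge, Question~\ref{q:volume} was open already for $\SL(4,\R)/\SL(3,\R)$.

\subsection{The main theorem}

We answer Question~\ref{q:volume} whenever the normalizer $N_G(H)$ has full real rank, that is, whenever $H$ is normalized by a maximal split torus of~$G$.

\begin{theorem}\label{thm:main}
Let $G$ be a connected real linear simple Lie group and $G/H$ a homogeneous space of reductive type with $\Rrank(N_G(H))=\Rrank(G)$. Then $G/H$ admits a quotient of finite volume if and only if $H$ is compact or $H=G$.
\end{theorem}

We actually show that volumes grow exponentially. Let $\mu$ be the Cartan projection of~$G$, let $B_T=\{g\in G \mid \Vert\mu(g)\Vert\leq T\}$, and let $y_0$ be the base point of $G/H$.

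\begin{theorem}\label{thm:growth}
In the setting of Theorem~\ref{thm:main}, suppose that $H$ is noncompact and that $\Rrank(H)<\Rrank(G)$. For any quotient $\Gamma\backslash G/H$, there exist $c,\kappa>0$ such that the image of $B_T\cdot y_0$ in $\Gamma\backslash G/H$ has volume at least $c\,e^{\kappa T}$ for all large~$T$.
\end{theorem}

\begin{remark}
The hypothesis on $N_G(H)$ cannot be dropped, since $\SO(2n,2)/\SO(2n,1)$ has compact quotients. Nor can the simplicity of~$G$: take $G=G_1\times G_2$ and $H=G_1$. We do not answer Question~\ref{q:volume} when the normalizer has smaller rank. In particular, we prove nothing about the pseudo-Riemannian hyperbolic spaces $\mathbb{H}^{p,q}$ with $p>q$.
\end{remark}

\subsection{Application 1: the spaces $\SL(n,\K)/\SL(m,\K)$}

Around 1990, Kobayashi conjectured that $\SL(n,\R)/\SL(m,\R)$ has no compact quotient for $n>m\geq 2$. This became a test case for the subject. Various ranges of $(n,m)$ were settled by Kobayashi \cite{kob92}, Labourie, Mozes and Zimmer \cite{zim94,lmz95,lz95}, Benoist \cite{ben96}, Shalom \cite{sha00}, Morita \cite{mor17}, and Tholozan \cite{tho15}. The last cases were obtained by Kassel--Tholozan \cite{kt} and Kassel--Morita--Tholozan \cite{kmt}. Theorem~\ref{thm:main} gives the stronger statement for finite volume, with one proof for all $(n,m)$.

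\begin{corollary}\label{cor:SL}
Let $\K$ be $\R$, $\C$, or the ring $\mathbb{H}$ of quaternions, and let $n>m\geq 2$. Every quotient of $\SL(n,\K)/\SL(m,\K)$ has infinite volume.
\end{corollary}

Indeed, the block subgroup $\SL(m,\K)$ is normalized by the real diagonal matrices.

\subsection{Application 2: Levi subgroups and other examples}

A Levi factor of a parabolic subgroup of $G$ contains a maximal split torus, which normalizes its derived subgroup. This gives examples in every simple group of real rank at least two, including the exceptional ones.

\begin{corollary}\label{cor:Levi}
Let $L$ be a Levi factor of a proper, nonminimal parabolic subgroup of~$G$. Every quotient of $G/[L,L]$ has infinite volume. The same holds for the spaces in Table~\ref{table}.
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
$G$ & $H$ & Conditions\\
\hline
$\SL(n,\K)$ & $\prod_i \SL(m_i,\K)$ & $\sum_i m_i\leq n$,\quad $2\leq m_1<n$\\
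$\Sp(2n,\K)$ & $\Sp(2m,\K)$ & $n>m\geq 1$,\quad $\K=\R$ or $\C$\\
$\SO(m+2j,\C)$ & $\SO(m,\C)$ & $m\geq 3$,\quad $j\geq 1$\\
$\SO(p+p',q+q')_0$ & $\SO(p,q)_0$ & $p\geq q\geq 1$,\quad $p'\geq q'\geq 1$,\quad $p+p'\geq 3$\\
$\SU(p+p',q+q')$ & $\SU(p,q)$ & $p\geq q\geq 1$,\quad $p'\geq q'\geq 1$\\
$\Sp(p+p',q+q')$ & $\Sp(p,q)$ & $p\geq q\geq 1$,\quad $p'\geq q'\geq 1$\\
\hline
\end{tabular}
\vspace{0.2cm}
\caption{Spaces $G/H$ with no quotient of finite volume. In each case $H$ is embedded by blocks, and together with its centralizer it generates a group of the same real rank as~$G$.}
\label{table}
\end{table}

\subsection{Sharpness and volume}

One step of our argument resembles the proof of the Sharpness Theorem in \cite[\S\,3]{kt}. Kassel and Tholozan write a Weyl translate of $\mu(\gamma)$ as $a+b$, where $a$ lies in a Cartan subspace of $H$ and $b$ is orthogonal to it. They observe that the $\gamma$-translate of a fixed compact subset of $G/H$ contains a point $k\exp(b)\cdot y_0$, with $k$ in a maximal compact subgroup~$K$. They then slide this point towards the origin, using cocompactness at each step, and obtain a linear estimate in the manner of the \v{S}varc--Milnor lemma.

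The same decomposition and the same point $k\exp(b)\cdot y_0$ appear in our proof, but we measure how much volume the translate occupies there. Under our hypothesis $b$ centralizes~$H$, so the available volume near $K\exp(b)\cdot y_0$ does not grow with~$b$. Properness then gives a strong upper bound on the growth of $\Gamma$ (Proposition~\ref{prop:packing}). Finite volume, on the other hand, forces large subsets of $G/H$ to overlap their translates substantially (Lemma~\ref{lem:CS}). We take large pieces of an orbit of a unipotent group normalized by~$H$. For these, the elements responsible for the overlaps typically have a Cartan projection that is too large for the two estimates to be compatible (Proposition~\ref{prop:gain}).

Some ingredients come from elsewhere. The local volume computation in Proposition~\ref{prop:packing} is of the kind used by Benoist--Kobayashi \cite{bk15}. Integrating a matrix coefficient of $L^2(\Gamma\backslash G)$ along $H$ is an idea of Margulis \cite{mar97}, and our treatment of amenable $H$ adapts his argument. The comparison of such coefficients with orbit counts appears in work of Leuzinger \cite{leu03} and Quint \cite{qui03}.

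\subsection{Organization of the paper}

Section~\ref{sec:reminders} fixes notation and recalls some standard facts. Section~\ref{sec:packing} contains the consequence of properness, and Section~\ref{sec:overlap} the lower bound on volumes. In Section~\ref{sec:unipotent} we estimate the effect of unipotent elements on the Cartan projection. Theorems \ref{thm:main} and~\ref{thm:growth} are proved in Section~\ref{sec:proof}.

\section{Reminders: Cartan decompositions and representations}\label{sec:reminders}

\subsection{The Cartan projection}

Let $\theta$ be a Cartan involution of $G$ preserving~$H$, with fixed group $K$ and decomposition $\g=\kk+\p$. We endow $\g$ with the scalar product obtained from the Killing form and~$\theta$. Let $\aaa$ be a maximal abelian subspace of~$\p$, of dimension $r=\Rrank(G)$. We denote by $\Sigma$ the set of restricted roots, by $\g_\alpha$ the root spaces, by $\g_0$ the centralizer of~$\aaa$, by $W$ the Weyl group, and by $\aaa^+$ a closed Weyl chamber.

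The Cartan projection $\mu:G\to\aaa^+$ is defined by $g\in Ke^{\mu(g)}K$. We also have $g\in Ke^vK$ for every $v\in W\cdot\mu(g)$. It satisfies
\begin{equation}\label{eq:subadd}
\Vert\mu(g_1gg_2)-\mu(g)\Vert\leq\Vert\mu(g_1)\Vert+\Vert\mu(g_2)\Vert
\end{equation}
(see \cite[\S\,2.2]{kt}). For $T>0$, the set $B_T$ is a compact, symmetric, bi-$K$-invariant neighborhood of the identity, and $B_TB_{T'}\subset B_{T+T'}$.

For a subspace $\mathfrak{l}\subset\g$ stable under $\theta$ and $\ad(\aaa)$, and for $v\in\aaa$, we set
\[
\rho_{\mathfrak l}(v)=\frac12\sum_{\alpha\in\Sigma}\dim(\mathfrak l\cap\g_\alpha)\,|\alpha(v)|.
\]
The function $\rho_\g$ is $W$-invariant. In Cartan coordinates, the Haar measure of $G$ has density $\prod_{\alpha>0}(\sinh\alpha)^{\dim\g_\alpha}$ (see \cite[Ch.\,I, \S\,5]{hel84}). Hence there is $c>0$ such that
\begin{equation}\label{eq:shell}
\mathrm{Haar}\{g\in G\mid \Vert\mu(g)-v\Vert\leq 1\}\geq c\,e^{\rho_\g(v)}\qquad\text{for all }v\in\aaa^+.
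\end{equation}

\subsection{Subgroups normalized by a maximal split torus}\label{subsec:H}

Replacing $H$ by its identity component replaces $G/H$ by a finite cover, which affects neither properness nor our statements on volumes. We therefore assume that $H$ is connected. The group $N_G(H)$ is $\theta$-stable and has real rank~$r$, so we may choose $\aaa$ to normalize~$\h$.

Let $\aaa_H=\aaa\cap\h$, let $\bb$ be its orthogonal complement in~$\aaa$, and let $\q$ be the orthogonal complement of $\h$ in~$\g$. Both $\h$ and $\q$ are stable under $\theta$ and $\ad(\aaa)$, and
\begin{equation}\label{eq:rho-sum}
\rho_\g=\rho_\h+\rho_\q .
\end{equation}

\begin{lemma}\label{lem:structure}
The space $\bb$ centralizes~$\h$, and $\aaa_H$ is a maximal abelian subspace of $\h\cap\p$.
\end{lemma}

\begin{proof}
The algebra $\h$ is the sum of $\h\cap\g_0$ and of the spaces $\h\cap\g_\alpha$. If $X\in\h\cap\g_\alpha$ is nonzero, then $[X,\theta X]\in\h$ is a nonzero multiple of the vector of $\aaa$ dual to~$\alpha$. That vector thus lies in~$\aaa_H$, so $\alpha$ vanishes on $\bb$ and not on~$\aaa_H$. It follows that $\bb$ centralizes~$\h$, and that the centralizer of $\aaa_H$ in $\h\cap\p$ is $\h\cap\g_0\cap\p=\aaa_H$.
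\end{proof}

The restricted roots of $H$ are therefore the $\alpha\in\Sigma$ with $\h\cap\g_\alpha\neq 0$. Choose a positive system $\Sigma_H^+$ among them, with closed chamber $\aaa_H^+\subset\aaa_H$, and set
\[
\chi=\sum_{\alpha\in\Sigma_H^+}\dim(\h\cap\g_\alpha)\,\alpha\ \in\aaa^*,
\qquad
\psi(v)=\max_{w\in W}\chi(w\cdot v).
\]
We have $\chi\leq\rho_\h$ and $\chi\leq\psi$ on~$\aaa$. The function $\psi$ is Lipschitz and $W$-invariant. With $K_H=K\cap H$, the integration formula for $H$ gives a constant $C$ such that
\begin{equation}\label{eq:HaarH}
\int_H F(h)\,\mathrm{d}h\leq C\int_{K_H}\int_{\aaa_H^+}\int_{K_H}F(ke^\lambda k')\,e^{\chi(\lambda)}\,\mathrm{d}k\,\mathrm{d}\lambda\,\mathrm{d}k'
\end{equation}
for all measurable $F\geq 0$.

\subsection{Representations and polynomials}

Every finite-dimensional real representation $(\tau,V)$ of $G$ has a $K$-invariant scalar product for which $\tau(\theta X)=-\tau(X)^{\mathsf T}$ for all $X\in\g$. We always use such a scalar product, and we write $\sigma_\tau(g)=\log\Vert\tau(g)\Vert$, where $\Vert\cdot\Vert$ is the operator norm.

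\begin{fact}[Tits \cite{tit71}; see also {\cite[\S\,6.1]{kt}}]\label{fact:tits}
Let $\chi^+\in\aaa^*$ be a dominant integral combination of restricted roots. There exist an integer $N\geq 1$ and an irreducible real representation $\tau$ of $G$ with highest restricted weight $N\chi^+$. It satisfies $\sigma_\tau(g)=N\chi^+(\mu(g))$ for all $g\in G$.
\end{fact}

\begin{fact}[Brudnyi--Ganzburg \cite{bg73}]\label{fact:remez}
Let $\mathcal C\subset\R^n$ be a convex body and $D\geq 1$. There is $C>0$ such that for every nonzero polynomial $f$ of degree at most $D$ and every $\eta>0$, the set $\{x\in\mathcal C\mid |f(x)|\leq\eta\sup_{\mathcal C}|f|\}$ has measure at most $C\eta^{1/D}$.
\end{fact}

The next fact is needed only when $\chi=0$.

\begin{fact}[Cowling \cite{cow79}; see also \cite{oh02}]\label{fact:cowling}
Suppose $r\geq 2$. There exist $C,\varepsilon>0$ such that, for every unitary representation $\pi$ of $G$ without nonzero invariant vectors and every $K$-invariant vector~$f$,
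\[
|\langle\pi(g)f,f\rangle|\leq C\,e^{-\varepsilon\Vert\mu(g)\Vert}\,\Vert f\Vert^2\qquad\text{for all }g\in G.
\]
\end{fact}

From now on, $\Gamma$ is a discrete subgroup of $G$ acting properly discontinuously on $G/H$. Except in the proof of Theorem~\ref{thm:main}, we assume that $H$ is noncompact and that $\Rrank(H)<r$. By Lemma~\ref{lem:structure}, this means that $\aaa_H\neq 0$ and $\bb\neq 0$. The letters $c,C$ denote positive constants that may change from line to line. They may depend on $G,H,\Gamma$ and on fixed auxiliary choices, but not on the variables $\gamma,\lambda,b,s,R$ used below.

\section{A packing inequality}\label{sec:packing}

\begin{proposition}\label{prop:packing}
For each $\gamma\in\Gamma$, choose $v_\gamma\in W\cdot\mu(\gamma)$, and write $v_\gamma=a_\gamma+b_\gamma$ with $a_\gamma\in\aaa_H$ and $b_\gamma\in\bb$. Then for all $s\geq 0$,
\[
\sum_{\gamma\in\Gamma,\ \Vert b_\gamma\Vert\leq s}e^{-\rho_\q(v_\gamma)}\leq C\,(1+s)^r .
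\]
\end{proposition}

\begin{proof}
A ball of radius $s$ in $\bb$ is covered by at most $C(1+s)^r$ unit balls. It is therefore enough to bound, uniformly in $b\in\bb$, the sum over those $\gamma$ with $\Vert b_\gamma-b\Vert\leq 1$. For such $\gamma$, consider
\[
S_\gamma=\{g\in B_1\mid ge^b\cdot y_0\in\gamma B_2\cdot y_0\}.
\]
If $g\in S_\gamma\cap S_{\gamma'}$, then $\gamma^{-1}\gamma'B_2\cdot y_0$ meets $B_2\cdot y_0$. By proper discontinuity, each $g$ lies in a bounded number of the sets $S_\gamma$, with a bound independent of~$b$. Thus $\sum_\gamma\mathrm{Haar}(S_\gamma)\leq C$, and it remains to prove that
\begin{equation}\label{eq:Sgamma}
\mathrm{Haar}(S_\gamma)\geq c\,e^{-\rho_\q(v_\gamma)} .
\end{equation}

Fix $\varepsilon>0$ so small that the $\varepsilon$-ball of $\g$ is mapped into $B_{1/2}$ by the exponential, and that $(X,Y)\mapsto e^Xe^Y$ is a diffeomorphism onto its image on a neighborhood of the product of the closed $\varepsilon$-balls of $\q$ and~$\h$. Write $v=v_\gamma$ and $\gamma=k_1e^vk_2$ with $k_1,k_2\in K$. Take $X\in\q$ and $Y\in\h$ with
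\[
\Vert X\Vert\leq\varepsilon,\qquad\Vert\Ad(e^{-v})X\Vert\leq\varepsilon,\qquad\Vert Y\Vert\leq\varepsilon,
\]
and let $g=k_1e^Xe^Y\in B_1$. The elements $e^Y$ and $e^{a_\gamma}$ fix $y_0$ and commute with $\exp(\bb)$. Hence
\[
\gamma^{-1}ge^b\cdot y_0=k_2^{-1}\exp\big(\Ad(e^{-v})X\big)\,e^{b-b_\gamma}\cdot y_0\in B_2\cdot y_0 ,
\]
which shows that $g\in S_\gamma$. The root space decomposition of $\q$ is orthogonal, so the admissible $X$ form a set of measure at least
\[
c\prod_{\alpha\in\Sigma}\min\big(1,e^{\alpha(v)}\big)^{\dim(\q\cap\g_\alpha)}=c\,e^{-\rho_\q(v)} .
\]
This proves \eqref{eq:Sgamma}.
\end{proof}

We shall apply this with $v_\gamma$ maximizing~$\chi$. The next lemma will allow us to control the corresponding~$b_\gamma$.

\begin{lemma}\label{lem:weyl}
For every $v\in\aaa$, there exists $v'\in W\cdot v$ such that $\chi(v')=\psi(v)$ and $\Vert v'-v\Vert\leq C\,(\psi(v)-\chi(v))$.
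\end{lemma}

\begin{proof}
Suppose that some root $\alpha$ satisfies $\chi(\alpha^\vee)>0$ and $\alpha(v)<0$, where $\alpha^\vee\in\aaa$ is the coroot. Replacing $v$ by its reflection $v-\alpha(v)\alpha^\vee$ moves it by $|\alpha(v)|\,\Vert\alpha^\vee\Vert$ and increases $\chi(v)$ by $|\alpha(v)|\,\chi(\alpha^\vee)$. Since $\Sigma$ is finite, the first quantity is at most $C$ times the second.

Repeat this operation as long as possible. It stops because $W\cdot v$ is finite. At the final point $v'$, no root hyperplane strictly separates $v'$ from the vector dual to~$\chi$. These two vectors then lie in a common closed chamber, so $\chi(v')=\psi(v)$. Adding up the displacements gives the inequality.
\end{proof}

\section{Volume and overlaps}\label{sec:overlap}

\subsection{Test measures}

Fix a nonzero $b_0\in\bb$, and let $\uu$ be the sum of the root spaces $\g_\alpha$ with $\alpha(b_0)>0$. This is a nonzero nilpotent subalgebra. It is normalized by~$H$, since $H$ centralizes~$b_0$.

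Let $R\geq e$ and $t=\log R$. Let $m_R$ be the image under $\exp$ of the uniform probability measure on the ball of radius $R$ in~$\uu$. It is invariant under conjugation by~$K_H$. Since $\Ad(e^X)$ is polynomial in $X\in\uu$, there is a constant $C_0$ such that
\begin{equation}\label{eq:size-u}
\Vert\mu(u)\Vert\leq C_0\,t\qquad\text{for all $u$ in the support of }m_R .
\end{equation}
We write $\E$ for the expectation over two independent elements $u,u'$ with law~$m_R$, and we set
\[
x_\lambda=u\,e^\lambda\,u'^{-1}\qquad\text{for }\lambda\in\aaa_H .
\]

Fix a continuous bi-$K$-invariant function $\beta\geq 0$ on~$G$, supported in~$B_1$, with integral~$1$. For $\gamma\in\Gamma$ and $x\in G$, let
\[
\omega_\gamma(x)=\int_G\beta(g)\,\beta(\gamma^{-1}gx)\,\mathrm{d}g .
\]

\begin{lemma}\label{lem:omega}
The function $\omega_\gamma$ is bi-$K$-invariant. It vanishes at $x$ unless $\Vert\mu(x)-\mu(\gamma)\Vert\leq 2$, and it is bounded by $C\,e^{-\rho_\g(\mu(\gamma))}$.
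\end{lemma}

\begin{proof}
The invariance follows from that of~$\beta$. If $\omega_\gamma(x)\neq 0$, then $x\in B_1\gamma B_1$, and \eqref{eq:subadd} gives the second claim.

For the third, let $\omega'(x)=\int_G\beta(g)\,\mathbf 1_{B_2}(\gamma^{-1}gx)\,\mathrm{d}g$. This function is bi-$K$-invariant and has integral $\mathrm{Haar}(B_2)$. It is at least $\omega_\gamma(x)/\sup\beta$ on $KxB_1$, a set which contains every $g$ with $\Vert\mu(g)-\mu(x)\Vert\leq 1$. By \eqref{eq:shell}, we get $\omega_\gamma(x)\leq Ce^{-\rho_\g(\mu(x))}$. We conclude using the second claim, as $\rho_\g$ is Lipschitz.
\end{proof}

\subsection{A lower bound for the volume}

Define
\begin{equation}\label{eq:I}
I(R)=\sum_{\gamma\in\Gamma}\ \int_{\aaa_H^+}e^{\chi(\lambda)}\,\E\big[\omega_\gamma(x_\lambda)\big]\,\mathrm{d}\lambda ,
\end{equation}
and let $M_R$ be the image of $B_{1+C_0t}\cdot y_0$ in $M=\Gamma\backslash G/H$.

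\begin{lemma}\label{lem:CS}
We have $\vol(M_R)\,I(R)\geq c$.
\end{lemma}

\begin{proof}
For $g\in G$ and $y\in G/H$, set
\[
\varphi(g)=\int\beta(gu^{-1})\,\mathrm{d}m_R(u),\qquad
\varphi^H(gH)=\int_H\varphi(gh)\,\mathrm{d}h,\qquad
\Phi(y)=\sum_{\gamma\in\Gamma}\varphi^H(\gamma^{-1}\cdot y).
\]
The groups $G$ and $H$ are unimodular. We normalize the measures on $G/H$ and $M$ so that the usual unfolding formulas hold. The function $\Phi$ on $M$ then has integral $\int_G\varphi=1$, and by \eqref{eq:size-u} it is supported in~$M_R$. The Cauchy--Schwarz inequality gives
\[
1\leq\vol(M_R)\int_M\Phi^2 .
\]
Unfolding, and then substituting $gu$ for~$g$, we find
\[
\int_M\Phi^2
=\sum_{\gamma\in\Gamma}\int_H\int_G\varphi(g)\,\varphi(\gamma^{-1}gh)\,\mathrm{d}g\,\mathrm{d}h
=\sum_{\gamma\in\Gamma}\int_H\E\big[\omega_\gamma(uhu'^{-1})\big]\,\mathrm{d}h .
\]
The last integrand is a bi-$K_H$-invariant function of~$h$, because $\omega_\gamma$ is bi-$K$-invariant and $m_R$ is invariant under conjugation by~$K_H$. Hence $\int_M\Phi^2\leq C\,I(R)$ by \eqref{eq:HaarH}.
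\end{proof}

\section{Unipotent perturbations increase the norm}\label{sec:unipotent}

The following estimate is uniform in~$\lambda$, however large $\lambda$ may be compared with~$R$. This uniformity is what allows us to do without sharpness.

\begin{proposition}\label{prop:gain}
Let $(\tau,V)$ be a nontrivial irreducible real representation of~$G$, and set
\[
\delta_\lambda=\sigma_\tau(x_\lambda)-\sigma_\tau(e^\lambda).
\]
Then $\delta_\lambda\geq 0$ for all $\lambda\in\aaa_H$ and all $u,u'\in\exp(\uu)$. Moreover, for every $\eta>0$ there exist $C,\kappa>0$ such that
\[
\E\big[e^{-\eta\delta_\lambda}\big]\leq C\,R^{-\kappa}\qquad\text{for all $\lambda\in\aaa_H$ and }R\geq e .
\]
\end{proposition}

\begin{proof}
Decompose $V$ into the mutually orthogonal eigenspaces of $\tau(b_0)$. The operator $\tau(e^\lambda)$ preserves each of them, while $\tau(\uu)$ strictly raises the eigenvalue. Thus $\tau(x_\lambda)$ is block triangular, with the same diagonal blocks as the block diagonal operator $\tau(e^\lambda)$. This gives $\delta_\lambda\geq 0$.

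The subalgebra generated by $\uu$ and $\theta\uu$ is normalized by the centralizer of $b_0$ in~$\g$. It is therefore a nonzero ideal, hence equal to~$\g$. Since $V$ has no nonzero $\g$-invariant vector, no nonzero vector is killed by $\tau(X)$ and $\tau(X)^{\mathsf T}$ for all $X\in\uu$. By compactness, there is $c>0$ such that
\begin{equation}\label{eq:no-fixed}
\max_{X\in\uu,\ \Vert X\Vert\leq 1}\big(\Vert\tau(X)\xi\Vert+\Vert\tau(X)^{\mathsf T}\xi\Vert\big)\geq c
\qquad\text{for every unit vector }\xi\in V .
\end{equation}

The operator $S=\tau(e^\lambda)/\Vert\tau(e^\lambda)\Vert$ is symmetric and positive with norm~$1$, so it fixes a unit vector~$\xi$. Consider the map
\[
P(X,X')=\tau(e^X)\,S\,\tau(e^{-X'})\qquad\text{on }\uu\times\uu .
\]
It is polynomial of degree at most $D=2\dim V$, and $\Vert P(X,X')\Vert=e^{\delta_\lambda}$ when $u=e^X$ and $u'=e^{X'}$. Its linear part is $P_1(X,X')=\tau(X)S-S\tau(X')$, and we have
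\[
P_1(X,0)\,\xi=\tau(X)\,\xi,\qquad P_1(0,X)^{\mathsf T}\xi=-\tau(X)^{\mathsf T}\xi .
\]
By \eqref{eq:no-fixed}, in a fixed orthonormal basis of~$V$, some matrix entry $f$ of $P$ has a linear part of norm at least~$c$, with $c$ independent of~$\lambda$.

The polynomial $(X,X')\mapsto f(RX,RX')$ thus has a linear part of norm at least~$cR$. All norms on the polynomials of degree at most $D$ are equivalent, so its supremum on the product of two unit balls is also at least~$cR$. By Fact~\ref{fact:remez}, we have $|f|>\sqrt R$, and hence $\delta_\lambda>t/2$, outside an event of probability at most $CR^{-1/(2D)}$. Since $\delta_\lambda\geq 0$ everywhere, we obtain
\[
\E\big[e^{-\eta\delta_\lambda}\big]\leq R^{-\eta/2}+C\,R^{-1/(2D)} .\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We now bound the quantity $I(R)$ of \eqref{eq:I}.

\begin{proposition}\label{prop:I}
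There exists $\kappa>0$ such that $I(R)\leq C\,t^{2r}R^{-\kappa}$ for all $R\geq e$.
\end{proposition}

\subsection{The nonamenable case}

\begin{proof}[Proof of Proposition~\ref{prop:I} when $\chi\neq 0$]
Apply Fact~\ref{fact:tits} to the dominant $W$-conjugate of~$\chi$. This gives a nontrivial irreducible representation $\tau$ with $\sigma_\tau=N\,\psi\circ\mu$. In the notation of Proposition~\ref{prop:gain},
\begin{equation}\label{eq:delta}
\psi(\mu(x_\lambda))-\psi(\lambda)=\delta_\lambda/N\geq 0 .
\end{equation}

For each $\gamma\in\Gamma$, consider the elements of $W\cdot\mu(\gamma)$ at which $\chi$ takes the value $\psi(\mu(\gamma))$. Among them, choose $v_\gamma$ whose $\bb$-component $b_\gamma$ has the smallest norm. Set
\[
n_\gamma=e^{\psi(\mu(\gamma))-\rho_\g(\mu(\gamma))} .
\]
By \eqref{eq:rho-sum} and the inequality $\chi\leq\rho_\h$, we have $n_\gamma\leq e^{-\rho_\q(v_\gamma)}$. Proposition~\ref{prop:packing} yields
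\begin{equation}\label{eq:packing}
\sum_{\Vert b_\gamma\Vert\leq s}n_\gamma\leq C\,(1+s)^r\qquad\text{for all }s\geq 0 .
\end{equation}

Fix $\gamma\in\Gamma$. Suppose that $\omega_\gamma(x_\lambda)\neq 0$ for some $\lambda\in\aaa_H^+$ and some $u,u'$ in the support of~$m_R$. By Lemma~\ref{lem:omega}, \eqref{eq:subadd} and \eqref{eq:size-u}, there exists
\begin{equation}\label{eq:close}
v\in W\cdot\mu(\gamma)\qquad\text{with}\qquad\Vert v-\lambda\Vert\leq(2+2C_0)\,t .
\end{equation}
In particular, $\lambda$ belongs to a subset $\Lambda_\gamma$ of $\aaa_H$ that depends only on $\gamma$ and~$R$ and has measure at most~$Ct^r$. We give two lower bounds for
\[
d=\psi(\mu(\gamma))-\chi(\lambda).
\]

First, we have $\chi(\lambda)\leq\psi(\lambda)$ and $\Vert\mu(x_\lambda)-\mu(\gamma)\Vert\leq 2$. By \eqref{eq:delta},
\begin{equation}\label{eq:first}
d\geq\delta_\lambda/N-C\geq-C .
\end{equation}

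Second, apply Lemma~\ref{lem:weyl} to the vector $v$ of \eqref{eq:close}. It gives $v'\in W\cdot\mu(\gamma)$ with $\chi(v')=\psi(\mu(\gamma))$ and
\[
\Vert v'-v\Vert\leq C\big(\psi(\mu(\gamma))-\chi(v)\big)\leq C\,(d+Ct).
\]
Since $\lambda\in\aaa_H$, the $\bb$-component of $v'$ has norm at most $\Vert v'-\lambda\Vert$. By the choice of $v_\gamma$, so does~$b_\gamma$. Using \eqref{eq:close} again, we find a constant $C_1\geq 1$ such that
\begin{equation}\label{eq:second}
d\geq\Vert b_\gamma\Vert/C_1-C_1t .
\end{equation}

Define $F(s)=\min\big(1,\,e^{(C_1t-s/C_1)/2}\big)$. By \eqref{eq:first} we have $e^{-d/2}\leq Ce^{-\delta_\lambda/(2N)}$. By \eqref{eq:first} and \eqref{eq:second} we have $e^{-d/2}\leq CF(\Vert b_\gamma\Vert)$. Multiplying these two inequalities and using the bound of Lemma~\ref{lem:omega}, we obtain
\[
e^{\chi(\lambda)}\,\omega_\gamma(x_\lambda)\leq C\,n_\gamma\,e^{-d}\leq C\,n_\gamma\,F(\Vert b_\gamma\Vert)\,e^{-\delta_\lambda/(2N)} .
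\]
The inequality between the outer terms is trivial when $\omega_\gamma(x_\lambda)=0$. We take expectations using Proposition~\ref{prop:gain}, integrate over $\Lambda_\gamma$, and sum over~$\gamma$:
\[
I(R)\leq C\,t^r\,R^{-\kappa}\sum_{\gamma\in\Gamma}n_\gamma\,F(\Vert b_\gamma\Vert).
\]
The function $F$ equals $1$ on $[0,C_1^2t]$ and decays exponentially, at a fixed rate, beyond this interval. By \eqref{eq:packing}, the last sum is at most $Ct^r$.
\end{proof}

\subsection{The amenable case}

\begin{proof}[Proof of Proposition~\ref{prop:I} when $\chi=0$]
Since $\aaa_H$ and $\bb$ are both nonzero, we have $r\geq 2$. The group $\Gamma$ is not a lattice in~$G$. Otherwise, Poincar\'e recurrence for a nontrivial element of $\exp(\aaa_H)$ acting on $\Gamma\backslash G$ would contradict proper discontinuity on $G/H$. Hence the representation $\pi$ of $G$ on $L^2(\Gamma\backslash G)$ has no nonzero invariant vector.

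The function $f(\Gamma g)=\sum_\gamma\beta(\gamma g)$ is continuous, compactly supported and $K$-invariant. By unfolding, $\langle\pi(x)f,f\rangle=\sum_\gamma\omega_\gamma(x)$. Take $\tau=\Ad$, so that $\sigma_\tau(x)$ and $\Vert\mu(x)\Vert$ are comparable up to multiplicative constants. Fact~\ref{fact:cowling} gives $\eta>0$ such that
\[
\sum_{\gamma\in\Gamma}\omega_\gamma(x)\leq C\,e^{-\eta\sigma_\tau(x)}\qquad\text{for all }x\in G .
\]
By Proposition~\ref{prop:gain},
\[
I(R)\leq C\int_{\aaa_H}e^{-\eta\sigma_\tau(e^\lambda)}\,\E\big[e^{-\eta\delta_\lambda}\big]\,\mathrm{d}\lambda\leq C\,R^{-\kappa} .\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By Lemma~\ref{lem:CS} and Proposition~\ref{prop:I}, the image of $B_{1+C_0t}\cdot y_0$ in $\Gamma\backslash G/H$ has volume at least $c\,t^{-2r}e^{\kappa t}$ for all $t\geq 1$. It remains to set $T=1+C_0t$ and to decrease~$\kappa$.
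\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $H=G$, then $G/H$ is a point. If $H$ is compact, then any lattice of $G$ gives a quotient of finite volume \cite{bor63}.

Suppose that $H$ is noncompact and $H\neq G$. If $\Rrank(H)<\Rrank(G)$, then every quotient has infinite volume by Theorem~\ref{thm:growth}. If $\Rrank(H)=\Rrank(G)$, then only finite groups act properly discontinuously on $G/H$ \cite[Cor.\,4.4]{kob89}, so it is enough to see that $G/H$ itself has infinite volume. If its volume were finite, Borel's density theorem \cite{bor60} would imply that $\h$ is an ideal of~$\g$. This is impossible, since $\g$ is simple and $0\neq\h\neq\g$.
\end{proof}

\end{document}
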